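\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\dist}{dist}

\title{\large\bf Powers of Supporting Functions and Weierstrass Theorems\\ for Convex Weights and Convex Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use signed combinations of powers of supporting affine functions to settle two problems on polynomial approximation in several variables. For a continuous log-concave weight $w$ on $\R^d$ that vanishes at infinity, we determine all uniform limits of weighted polynomials $w^nP_n$ with $\deg P_n\le n$. They are the continuous functions that vanish outside an explicit open set, and membership in this set is decided by the restrictions of $w$ to lines. This extends to every dimension Totik's solution of a problem of Borwein and Saff. We also prove Kro\'o's conjecture: on the boundary of any origin-symmetric convex body, every continuous function is a uniform limit of sums of two homogeneous polynomials. Neither result assumes any smoothness.
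\end{abstract}

\section{Introduction}

A simple way to replace a norm by a polynomial is to pick finitely many supporting functionals $v_1,\dots,v_N$ of its unit ball and form
\begin{equation}\label{eq:powers}
p(x)=\sum_{i=1}^N \ip{v_i}{x}^n,\qquad n\text{ even}.
\end{equation}
Ahmadi and Jungers \cite{AJ}, following Mason, Boscain and Chitour \cite{MBC}, choose the $v_i$ by a compactness argument and obtain in this way convex polynomial Lyapunov functions for stable switched linear systems. Their application needs only that $p^{1/n}$ be close to the norm. In this paper we ask for more. Can the same building blocks reproduce the $n$-th power of a convex function itself, with a relative error that tends to zero?

This question is the obstacle in two problems of approximation theory. Write $\Pi_n$ for the real polynomials on $\R^d$ of total degree at most $n$. The first problem is to describe, for a given weight $w=e^{-Q}$, the functions $f$ for which
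\begin{equation}\label{eq:weighted}
w^nP_n\to f\quad\text{uniformly on }\R^d,\qquad P_n\in\Pi_n .
\end{equation}
The weight changes with the degree, so the polynomials have to follow $e^{nQ}$ wherever $f\ne0$. For $d=1$ and convex $Q$, the problem was posed by Borwein and Saff \cite{BS} and solved by Totik \cite{T00}. We solve it for all $d$, in terms of the following set.

\begin{definition}\label{def:D}
Let $w:\R^d\to[0,\infty)$ be continuous, log-concave, not identically zero, and tend to zero at infinity. Put $Q=-\log w$ and $\Omega=\{w>0\}$. Let $\omega$ be the probability measure $ds/(\pi\sqrt{s(2-s)})$ on $[0,2]$. For $a\in\Omega$ and $v\in\R^d$, define
\begin{equation}\label{eq:kappa}
\Psi(a,v)=\int_0^2\frac{Q(a)-Q(a+sv)}{s}\,d\omega(s),\qquad \kappa(a)=\sup_{v\in\R^d}\Psi(a,v),
\end{equation}
where $\Psi$ may equal $-\infty$. The \emph{approximation set} of $w$ is $D=\{a\in\Omega:\kappa(a)<1\}$.
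\end{definition}

We show that the limits in \eqref{eq:weighted} are exactly the continuous functions that vanish outside $D$.

The second problem is a conjecture of Kro\'o (see \cite{BK}). It asserts that if $K$ is an origin-symmetric convex body, then every continuous function on $\partial K$ is a uniform limit of sums of two homogeneous polynomials (forms). Two forms are needed because each form is even or odd. We prove the conjecture for all $K$.

Sums like \eqref{eq:powers} cannot do this as they stand, because positive coefficients leave a fixed error at a corner (Example~\ref{ex:square}). Our main observation is that signed coefficients remove the error. At distance of order $1/n$ from a point, $n$-th powers of supporting functions become exponentials $e^{\ip{\xi}{y}}$. The available slopes $\xi$ fill a relatively open set in precisely those directions in which the convex function fails to be affine. Uniqueness for the Laplace transform then shows that these exponentials are enough. Thus a singular point supplies the extra supporting functions needed to handle it.

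\subsection{Related work}
In one variable, the interval on which a weighted polynomial lives was identified by Mhaskar and Saff \cite{MS} and Rakhmanov \cite{R}. Lubinsky and Saff \cite{LS} solved \eqref{eq:weighted} for $Q=|x|^\alpha$ with $\alpha>1$. Totik \cite{T00} treated all convex $Q$, and Benko \cite{B} weakened the convexity hypothesis. That theory rests on logarithmic potentials; see \cite{ST}, which also contains an appendix by Bloom on weighted extremal functions in several variables. For $d\ge2$, the closest work we know is that of Kro\'o \cite{K19}, on approximation in the whole space for a class of convex functions $1/w$ of linear growth. We are not aware of an earlier solution of \eqref{eq:weighted} for general convex $Q$ when $d\geq 2$, or of an explicit description of the relevant set.

Kro\'o's conjecture was proved in the plane by Benko and Kro\'o \cite{BK} and by Varj\'u \cite{V}. In higher dimensions it was proved for polytopes and for positively curved $C^2$ surfaces \cite{V}, for $C^{1+\epsilon}$ surfaces \cite{BK}, and for $C^1$ surfaces by Kro\'o and Szabados \cite{KS}. Totik \cite{T13} gave an elementary proof of the planar and $C^1$ cases. To our knowledge, the general case has remained open in dimension three and higher.

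Several of our ingredients are borrowed. The use of powers of supporting functionals together with compactness comes from \cite{AJ,MBC}. Localization by fast decreasing polynomials is familiar from the smooth case \cite{BK,T13}. The passage from a uniqueness theorem to a density theorem is the classical route to M\"untz's theorem. The duality in Section~\ref{sec:tangent} is modeled on the theory of extremal discs in convex domains \cite{L} and of extremal ellipses in real convex bodies \cite{BLM}, although we use no result from it.

\subsection{Organization and contributions of the paper}
Section~\ref{sec:scale} studies convex functions at the scale $1/n$ and derives a general criterion for approximation (Proposition~\ref{prop:criterion}). In Section~\ref{sec:forms}, we apply it to powers of supporting functionals of a norm and prove Kro\'o's conjecture (Theorem~\ref{thm:kroo}).

Section~\ref{sec:weights} contains our main result, the solution of \eqref{eq:weighted} (Theorem~\ref{thm:main}). There the natural building blocks are exponentials of supporting functions of $Q$, which are not polynomials. We show that they can be imitated by polynomials of degree $\theta n$ whenever $\theta>\kappa(a)$ (Proposition~\ref{prop:tangent}). We also identify $D$ as the interior of the contact set of the weighted extremal function (Corollary~\ref{cor:contact}) and compute it in examples. Section~\ref{sec:future} lists what our method leaves open.

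\section{Supporting functions at the scale $1/n$}\label{sec:scale}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_\infty$ for the supremum norm. The letters $c,C$ denote positive constants that do not depend on $n$. Sequences may be indexed by any infinite set of positive integers, and the index is kept when we pass to a subsequence. We set
\[
\rho_n(u)=1+n\min\{1,|u|\}.
\]
An affine function $\ell$ \emph{supports} a convex function $F$ at $a$ if $\ell\le F$ and $\ell(a)=F(a)$. For a convex $q:\R^d\to\R$, let $G(q)$ be the convex hull of the gradients of $q$ at its points of differentiability. For $\xi\in G(q)$, the function $\ip{\xi}{y}-q(y)$ is bounded above. Standard facts about convex functions are taken from \cite{Roc}.

\begin{lemma}\label{lem:blowup}
Let $F:\R^d\to(-\infty,\infty]$ be convex and finite near $a$, and let $a_n\to a$. Along a subsequence, the functions
\[
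q_n(y)=n\big(F(a_n+y/n)-F(a_n)\big)
\]
converge locally uniformly to a convex function $q:\R^d\to\R$. For each $\xi\in G(q)$ there are $b\in\R$ and affine functions $\ell_n$, each a convex combination of supporting functions of $F$, such that
\begin{equation}\label{eq:ell}
\nabla\ell_n\to\xi,\qquad n\big(\ell_n(a_n)-F(a_n)\big)\to b .
\end{equation}
\end{lemma}

\begin{proof}
Since $F$ is Lipschitz near $a$, the first claim follows from the Arzel\`a--Ascoli theorem. Suppose that $\xi=\nabla q(y_0)$, and for large $n$ let $\ell_n$ support $F$ at $a_n+y_0/n$. The vectors $\nabla\ell_n$ are bounded, and $\nabla\ell_n$ is a subgradient of $q_n$ at $y_0$. Each of their limit points is therefore a subgradient of $q$ at $y_0$, and so equals $\xi$. Moreover, $n(\ell_n(a_n)-F(a_n))=q_n(y_0)-\ip{\nabla\ell_n}{y_0}$ converges. Taking convex combinations gives the general case.
\end{proof}

The next lemma is what allows us to dispense with smoothness.

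\begin{lemma}\label{lem:laplace}
Let $q:\R^d\to\R$ be convex and let $\sigma$ be a finite signed Borel measure on $\R^d$. If
\[
\int e^{\ip{\xi}{y}-q(y)}\,d\sigma(y)=0\qquad\text{for all }\xi\in G(q),
\]
then $\sigma(\R^d)=0$.
\end{lemma}

\begin{proof}
Take $\xi_0$ in the relative interior of $G(q)$. Let $E$ be the span of $G(q)-\xi_0$ and $\pi$ the orthogonal projection onto $E$. The locally Lipschitz function $q(y)-\ip{\xi_0}{y}$ has its gradient in $E$ almost everywhere. It therefore equals $\tilde q(\pi y)$ for a continuous function $\tilde q$ on $E$.

Consider the finite measure $\tau=e^{-\tilde q}\,\pi_*\sigma$ on $E$. For all small $\eta\in E$ we have $\xi_0+\eta\in G(q)$. Hence $\int e^{\ip{\eta}{z}}d\tau(z)$ converges absolutely and equals zero. This integral is holomorphic in $\eta$ on a tube around $iE$, so it vanishes on the tube. The Fourier transform of $\tau$ is thus zero. It follows that $\tau=0$, and then $\pi_*\sigma=0$.
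\end{proof}

To localize, we use a Jackson-type kernel.

\begin{lemma}\label{lem:peak}
For each $\delta>0$ there are polynomials $J_n$ on $\R^d$ of degree at most $\delta n$ and a continuous function $\chi\ge0$ with $\chi(0)=1$ such that
\begin{enumerate}
\item[(a)] $J_n(y/n)\to\chi(y)$ locally uniformly;
\item[(b)] $|J_n(u)|\le C(1+n|u|)^{-d-2}$ for $|u|\le1$, and hence $\chi(y)\le C(1+|y|)^{-d-2}$;
\item[(c)] $|J_n(u)|\le(2|u|)^{\delta n}$ for $|u|\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=2d+2$ and let $N$ be the largest odd integer with $dk(N-1)\le\delta n$. Then $N\geq cn$ and $N/n\to h=\delta/(dk)$. With $T_N$ the Chebyshev polynomial, put
\[
J_n(u)=\prod_{i=1}^d\Big(\frac{T_N(u_i)}{Nu_i}\Big)^k,\qquad
\chi(y)=\prod_{i=1}^d\Big(\frac{\sin hy_i}{hy_i}\Big)^k .
\]
The identity $T_N(\sin\phi)=\pm\sin N\phi$ gives (a). It also gives $|T_N(t)|\le\min\{1,N|t|\}$ on $[-1,1]$, which implies (b). Finally, $|T_N(t)|\le2^{N-1}|t|^N$ for $|t|\ge1$, which implies (c).
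\end{proof}

We can now state the criterion used in both of our theorems. Its hypothesis concerns one sequence of points and one slope at a time, and requires no uniformity in either.

\begin{proposition}\label{prop:criterion}
For each $n$, let $\cP_n$ be a finite-dimensional space of bounded real functions on $\R^d$. Let $A\subset\R^d$ be compact. Let $\chi\not\equiv0$ be continuous with $0\le\chi(y)\le C(1+|y|)^{-d-2}$.

Suppose that every convergent sequence $(a_n)$ in $A$ has a subsequence and an associated convex function $q:\R^d\to\R$ with the following property. For each $\xi\in G(q)$ there are $p_n\in\cP_n$ and a constant $C'$ such that, along the subsequence,
\begin{enumerate}
\item[(i)] $|p_n(x)|\le C'\rho_n(x-a_n)^{-d-2}$ for all $x\in\R^d$ and all large $n$;
\item[(ii)] $p_n(a_n+y/n)\to\chi(y)e^{\ip{\xi}{y}-q(y)}$ locally uniformly.
\end{enumerate}
Then $\dist(f,\cP_n)\to0$ in the supremum norm for every continuous $f$ that vanishes outside $A$.
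\end{proposition}

\begin{proof}
We may assume that $\int\chi=1$. Suppose that $\dist(f,\cP_n)\ge2\epsilon>0$ for infinitely many $n$, and consider only these $n$. The unit sphere of $\cP_n+\R f$ is compact, so there is a finite set on which every $g$ in this space attains at least $\frac12\|g\|_\infty$ in absolute value. The Hahn--Banach theorem on this set yields a finitely supported measure $\mu_n$ of total variation one that annihilates $\cP_n$ and has $\int f\,d\mu_n\ge\epsilon$.

We first find a point near which $\mu_n$ has a substantial average. Put
\[
I_n(a)=\int\chi(n(x-a))\,d\mu_n(x),\qquad M_n(a)=\int\rho_n(x-a)^{-d-1}\,d|\mu_n|(x)>0 .
\]
The functions $x\mapsto\int_Af(a)\,n^d\chi(n(x-a))\,da$ converge uniformly to $f$. Hence, for large $n$,
\[
\|f\|_\infty\int_An^d|I_n(a)|\,da\ge\epsilon/2 .
\]
On the other hand,
\[
\int_An^dM_n(a)\,da\le\int_{\R^d}(1+|y|)^{-d-1}dy+\frac{\operatorname{vol}(A)}{n}\le C .
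\]
Consequently there are $c>0$ and points $a_n\in A$ with $|I_n(a_n)|\ge cM_n(a_n)$. Pass to a subsequence along which $(a_n)$ converges and the hypothesis holds.

Let $\nu_n$ be the image of $\mu_n/M_n(a_n)$ under $x\mapsto n(x-a_n)$. Then
\begin{equation}\label{eq:nu}
\int(1+\min\{n,|y|\})^{-d-1}\,d|\nu_n|(y)=1 .
\end{equation}
Along a further subsequence, $\nu_n$ converges vaguely to a signed Radon measure $\nu$ with $\int(1+|y|)^{-d-1}d|\nu|\le1$.

Suppose that $g_n$ converges locally uniformly to a continuous function $g$, and that $|g_n(y)|\le C'(1+\min\{n,|y|\})^{-d-2}$. Then $\int g_n\,d\nu_n\to\int g\,d\nu$. Indeed, by \eqref{eq:nu}, the region $|y|\ge R$ contributes at most $C'/(1+R)$ once $n\ge R$.

Taking $g_n=\chi$ gives $|\int\chi\,d\nu|\ge c$. Taking $g_n(y)=p_n(a_n+y/n)$, whose integral against $\nu_n$ is zero, gives
\[
\int e^{\ip{\xi}{y}-q(y)}\chi(y)\,d\nu(y)=0\qquad\text{for all }\xi\in G(q).
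\]
This contradicts Lemma~\ref{lem:laplace} for the finite measure $\sigma=\chi\nu$.
\end{proof}

\section{Homogeneous polynomials and convex surfaces}\label{sec:forms}

We begin with the case in which powers of supporting functions are already polynomials.

\subsection{The need for signed coefficients}
The construction \eqref{eq:powers} fails even for the constant function on a square.

\begin{example}\label{ex:square}
Let $p$ be a sum of $n$-th powers of linear forms on $\R^2$, with $n\ge2$ even. Since $(s+t)^n+(s-t)^n\ge2(s^n+t^n)$, we have
\[
p(1,1)+p(1,-1)\ge2\big(p(1,0)+p(0,1)\big).
\]
If $|p-1|\le\epsilon$ on the boundary of $[-1,1]^2$, then $2(1+\epsilon)\ge4(1-\epsilon)$. So $\epsilon\ge1/3$, whatever the degree.
\end{example}

\subsection{Existence of approximating forms}
Once signs are allowed, there is no obstruction.

\begin{theorem}\label{thm:kroo}
Let $K\subset\R^{d+1}$, $d\ge1$, be an origin-symmetric convex body. For every continuous $f:\partial K\to\R$ there are forms $H_n$ of degree $n$ such that $H_n+H_{n-1}\to f$ uniformly on $\partial K$. More precisely, $H_n$ tends to the even part of $f$ along even $n$, and to the odd part along odd $n$.
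\end{theorem}

Let $\|\cdot\|$ be the norm with unit ball $K$. We work in an affine chart, where the norm becomes the convex function $W(x)=\|(x,1)\|$ on $\R^d$. Note that $c(1+|x|)\le W(x)\le C(1+|x|)$.

\begin{proposition}\label{prop:chart}
Every continuous function of compact support on $\R^d$ is a uniform limit of functions $P_n/W^n$ with $P_n\in\Pi_n$.
\end{proposition}

\begin{proof}
We verify the hypothesis of Proposition~\ref{prop:criterion} for $\cP_n=W^{-n}\Pi_n$ and an arbitrary compact set $A$. Take $J_n$ and $\chi$ from Lemma~\ref{lem:peak} with $\delta=1$. Fix $\eta>0$ such that
\[
\eta\,W(a)\,|x-a|\le W(x)/4\qquad\text{for all }a\in A,\ x\in\R^d .
\]

We first note that every supporting function $\ell$ of $W$ satisfies $|\ell|\le W$. To see this, let $\Lambda$ be the linear form on $\R^{d+1}$ with $\Lambda(x,1)=\ell(x)$. The convex function $\|\cdot\|-\Lambda$ is nonnegative on the open upper half-space and vanishes at a point of it. This local minimum is global, so $\Lambda\le\|\cdot\|$. By symmetry, $|\Lambda|\le\|\cdot\|$.

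Now let $a_n\to a$ in $A$. Apply Lemma~\ref{lem:blowup} to $F=W$, call the limit $q_0$, and set $q=q_0/W(a)$. Given $\xi\in G(q)$, let $\ell_n$ and $b$ be provided by that lemma for the slope $W(a)\xi\in G(q_0)$. Then $|\ell_n|\le W$, and locally uniformly in $y$,
\begin{equation}\label{eq:powerlimit}
\Big(\frac{\ell_n(a_n+y/n)}{W(a_n+y/n)}\Big)^n\to e^{b/W(a)}\,e^{\ip{\xi}{y}-q(y)} .
\end{equation}
Define
\[
U_n(x)=\eta W(a_n)(x-a_n),\qquad P_n(x)=\ell_n(x)^n\,J_n\big(U_n(x)/\ell_n(x)\big).
\]
Since $\deg J_n\le n$, we have $P_n\in\Pi_n$. At $x=a_n+y/n$, the argument of $J_n$ is $(\eta y+o(1))/n$. By \eqref{eq:powerlimit}, the functions $p_n=e^{-b/W(a)}P_n/W^n$ therefore satisfy (ii), with the kernel $y\mapsto\chi(\eta y)$.

By continuity, it is enough to check (i) where $\ell_n(x)\ne0$. Write $u=U_n(x)/\ell_n(x)$. If $|u|\le1$, then
\[
\frac{|P_n(x)|}{W(x)^n}\le C(1+n|u|)^{-d-2}\qquad\text{and}\qquad |u|\ge\frac{|U_n(x)|}{W(x)}\ge c\min\{1,|x-a_n|\}.
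\]
If $|u|>1$, then Lemma~\ref{lem:peak}(c) gives $|P_n(x)|\le(2|U_n(x)|)^n\le2^{-n}W(x)^n$. In both cases (i) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kroo}]
We may assume that $f$ is even or odd, and consider only $n$ of the same parity. Using a partition of unity made of even functions, we may also assume that $f$ vanishes near a coordinate hyperplane, say $\{X_{d+1}=0\}$. Then $g(x)=f\big((x,1)/W(x)\big)$ is continuous and has compact support.

Take $P_n\in\Pi_n$ with $P_n/W^n\to g$ uniformly, and let $H_n$ be the form of degree $n$ with $H_n(x,1)=P_n(x)$. We have $H_n\big((x,1)/W(x)\big)=P_n(x)/W(x)^n$. Hence $|H_n-f|\le\|P_n/W^n-g\|_\infty$ on the part of $\partial K$ where $X_{d+1}>0$. By parity and continuity, the same bound holds on all of $\partial K$.
\end{proof}

\section{Weighted polynomials and convex external fields}\label{sec:weights}

Throughout this section, $w,Q,\Omega,\kappa$ and $D$ are as in Definition~\ref{def:D}. The set $\Omega$ is open and convex. Since $Q$ is convex with bounded sublevel sets, there are constants $c_0,C_0>0$ with
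\begin{equation}\label{eq:growth}
Q(x)\ge c_0|x|-C_0\qquad\text{for all }x\in\R^d .
\end{equation}

\begin{theorem}\label{thm:main}
A function $f:\R^d\to\R$ is the uniform limit of a sequence $w^nP_n$ with $P_n\in\Pi_n$ if and only if it is continuous and vanishes outside $D$.
\end{theorem}

We start with some elementary properties of $\kappa$.

\begin{lemma}\label{lem:kappa}
The supremum in \eqref{eq:kappa} is attained, and $\kappa$ is upper semicontinuous on $\Omega$. The set $D$ is open, bounded and nonempty.
\end{lemma}

\begin{proof}
Let $a$ range over a compact subset of $\Omega$. The subgradients of $Q$ are bounded there by some $L$, so the integrand in \eqref{eq:kappa} is at most $L|v|$. By \eqref{eq:growth}, it is also at most $C/s-c_0|v|$. Choose $\epsilon>0$ with $L\,\omega([0,\epsilon])\le c_0/4$ and $\omega([\epsilon,2])\ge1/2$. Then $\Psi(a,v)\le C/\epsilon-c_0|v|/4$. As $\Psi(a,0)=0$, the supremum may be restricted to a fixed ball.

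Since $w$ is continuous, the integrand is a continuous function of $(a,v)$ with values in $[-\infty,\infty)$. By Fatou's lemma, $\Psi$ is upper semicontinuous. This proves the first two claims and shows that $D$ is open.

If $x_0$ minimizes $Q$, then $\kappa(x_0)=0$. Taking $v=(x_0-a)/2$ and using convexity gives $\kappa(a)\ge(Q(a)-Q(x_0))/2$, so $D$ is bounded.
\end{proof}

\subsection{Non-existence of approximants outside $D$}
The necessity of the condition in Theorem~\ref{thm:main} comes from a classical estimate on a single line.

\begin{proposition}\label{prop:outside}
Every point of $\Omega\setminus D$ is a limit of points $x\in\Omega$ with the following property: there is $B<0$ such that
\begin{equation}\label{eq:decay}
w(x)^n|P(x)|\le e^{nB}\,\|w^nP\|_\infty\qquad\text{for all }n\text{ and all }P\in\Pi_n .
\end{equation}
\end{proposition}

\begin{proof}
Let $a\in\Omega\setminus D$. Choose $v$ with $\Psi(a,v)=\kappa(a)\ge1$, and put $g(s)=Q(a+sv)-Q(a)$. The function $g(s)/s$ is bounded below on $(0,2]$ and has integral $-\kappa(a)$, so it is $\omega$-integrable.

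Suppose first that $\kappa(a)>1$. Let $P\in\Pi_n$ with $\|w^nP\|_\infty\le1$, and put $s(\zeta)=1-(\zeta+\zeta^{-1})/2$. The function $\zeta^ne^{-nQ(a)}P(a+s(\zeta)v)$ is a polynomial in $\zeta$. At $\zeta=e^{it}$ its modulus is at most $e^{ng(1-\cos t)}$, and $\omega$ is the distribution of $1-\cos t$ for uniform $t$. We bound the logarithm of its modulus at $\zeta=r\in(0,1)$ by the Poisson integral. For $r$ near $1$, this gives \eqref{eq:decay} at $x=a+s(r)v$ with
\[
B=B(r)=\log\frac1r+\int_0^2\frac{1-r^2}{(1-r)^2+2rs}\,g(s)\,d\omega(s)-g(s(r)).
\]
We have $s(r)=-(1-r)^2/(2r)$, so the last term is $O((1-r)^2)$. The kernel divided by $1-r$ tends to $1/s$ as $r\to1$, and it is at most $2/s$ for $r\ge1/2$. By dominated convergence, $B(r)/(1-r)\to1-\kappa(a)<0$. This proves the claim for $a$.

Now suppose that $\kappa(a)=1$. For small $\epsilon>0$, put $a'=a-2\epsilon v$ and $v'=(1+\epsilon)v$. Then $a'+sv'=a+s'v$, where $s'=s-\epsilon(2-s)\le s$. Since slopes of chords of a convex function are monotone in both endpoints,
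\[
\frac{Q(a')-Q(a'+sv')}{s}=-(1+\epsilon)\,\frac{g(s')-g(-2\epsilon)}{s'+2\epsilon}\ge-(1+\epsilon)\,\frac{g(s)}{s}.
\]
Thus $\kappa(a')\ge1+\epsilon$, and $a$ is a limit of points covered by the first case.
\end{proof}

\subsection{Existence of tangent polynomials}\label{sec:tangent}
Let $\cM$ be the set of affine functions $\ell\le Q$, viewed as a closed convex subset of $\R^{d+1}$. The next result provides polynomial substitutes for the functions $e^{n\ell}$ with $\ell\in\cM$.

\begin{proposition}\label{prop:tangent}
Let $a_n\to a\in\Omega$ and $\theta>\kappa(a)$. Let $\ell_n\in\cM$ satisfy \eqref{eq:ell} with $F=Q$. Then there are polynomials $P_n$ of degree at most $\theta n$ such that $|P_n|\le Ce^{nQ}$ on $\R^d$ for large $n$, and
\[
e^{-nQ(a_n)}P_n(a_n+y/n)\to e^{b+\ip{\xi}{y}}\qquad\text{locally uniformly in }y .
\]
\end{proposition}

The polynomial $P_n$ will be a superposition of exponentials along a path in $\cM$. We obtain the path from a problem dual to \eqref{eq:kappa}.

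Let $\ell$ support $Q$ at $a$. Call a $C^\infty$ map $s\mapsto\lambda_s$ from $[0,2]$ to $\cM$ \emph{admissible} if $\lambda_s=\ell$ for $s$ near $0$ and $\lambda_2\in\inter\cM$. For such a path, set
\[
\eta(\lambda)=\int\nabla\lambda_s\,d\omega(s),\qquad
\beta(\lambda)=\int\frac{Q(a)-\lambda_s(a)}{s}\,d\omega(s)\in[0,\infty).
\]

\begin{lemma}\label{lem:dual}
If $\theta>\kappa(a)$, there is an admissible path with $\eta(\lambda)=0$ and $\beta(\lambda)<\theta$.
\end{lemma}

\begin{proof}
The admissible paths form a convex set, on which $\eta$ and $\beta$ are affine. Hence $\varphi(z)=\inf\{\beta(\lambda):\eta(\lambda)=z\}$ is a convex function from $\R^d$ to $[0,\infty]$. We must show that $\varphi(0)\le\kappa(a)$.

By \eqref{eq:growth}, every affine $m$ with $|\nabla m|<c_0$ and $m(0)<-C_0$ lies in $\inter\cM$. Consider the paths $\phi(s)\ell+(1-\phi(s))m$, where $\phi:[0,2]\to[0,1]$ is smooth, equals $1$ near $0$, vanishes at $2$, and has small integral. As $m$ varies, their values of $\eta$ cover a ball around the origin. So $\varphi$ is finite near $0$ and has a subgradient $v$ there. For every admissible $\lambda$ we then have
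\begin{equation}\label{eq:subgrad}
\varphi(0)\le\beta(\lambda)-\ip{v}{\eta(\lambda)}=\int\frac{Q(a)-\lambda_s(a+sv)}{s}\,d\omega(s).
\end{equation}

We now choose $\lambda_s$ so that it nearly supports $Q$ at $a+sv$. Let $\epsilon>0$ be small. The function $Q_\epsilon=\min\{Q,1/\epsilon\}$ is continuous. Also, $Q$ is the pointwise supremum of $\cM$, and hence of $\inter\cM$. A smooth partition of unity on $[0,2]$ therefore gives a smooth path $m_s\in\inter\cM$ with
\[
m_s(a+sv)\ge Q_\epsilon(a+sv)-\epsilon^2\qquad\text{for }0\le s\le2 .
\]
Let $\lambda_s=\phi(s)\ell+(1-\phi(s))m_s$, where now the cutoff $\phi$ equals $1$ on $[0,\epsilon]$ and $0$ on $[2\epsilon,2]$. This path is admissible.

For small $\epsilon$ we have $Q_\epsilon\ge\ell$ on the segment $[a,a+2v]$, so that $\lambda_s(a+sv)\ge\ell(a+sv)-\epsilon s$. The integrand in \eqref{eq:subgrad} is thus at most $|\ip{\nabla\ell}{v}|+\epsilon$. For each $s>0$, it tends to $(Q(a)-Q(a+sv))/s$ as $\epsilon\to0$. Fatou's lemma gives $\varphi(0)\le\Psi(a,v)\le\kappa(a)$.
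\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tangent}]
By \eqref{eq:ell}, $\ell_n$ converges to $\ell(x)=Q(a)+\ip{\xi}{x-a}$, which supports $Q$ at $a$. Take $\lambda$ from Lemma~\ref{lem:dual} and write $\beta=\beta(\lambda)\in[0,\theta)$.

We first move the starting point of the path to $\ell_n$. Choose a smooth $\phi:[0,2]\to[0,1]$ with $\phi(0)=1$, supported where $\lambda_s=\ell$. Choose a smooth $\psi$, supported in a closed interval near $2$ on which $\lambda_s\in\inter\cM$, with $\int\psi\,d\omega=\int\phi\,d\omega$. The two supports are disjoint because $\ell\notin\inter\cM$. Put
\[
\lambda^n_s(x)=\lambda_s(x)+\phi(s)\big(\ell_n(x)-\ell(x)\big)-\psi(s)\ip{\nabla\ell_n-\xi}{x}.
\]
For large $n$ this path lies in $\cM$. It starts at $\ell_n$, its gradient has $\omega$-mean zero, and it converges to $\lambda$ in $C^\infty$.

Expand the paths in cosine series whose coefficients are real affine functions of $x$:
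\[
\lambda_{1-\cos t}=\sum_{j\ge0}m_j\cos jt,\qquad\lambda^n_{1-\cos t}=\sum_{j\ge0}m_{n,j}\cos jt .
\]
In any norm on affine functions, $\sum_j(1+j^2)\|m_j\|<\infty$ and $\sum_j(1+j^2)\|m_{n,j}-m_j\|\to0$. The mean of $(1-\cos jt)/(1-\cos t)$ over a period is $j$. Since $\lambda_0(a)=Q(a)$, it follows that
\begin{equation}\label{eq:beta}
\beta=\sum_j j\,m_j(a).
\end{equation}

For $|\zeta|\le1$, define $\Phi_n(\zeta,x)=\sum_jm_{n,j}(x)\zeta^j$. Then $\Phi_n(1,\cdot)=\ell_n$, and
\begin{equation}\label{eq:RePhi}
\operatorname{Re}\Phi_n(e^{it},x)=\lambda^n_{1-\cos t}(x)\le Q(x)\qquad\text{for all }x\in\R^d .
\end{equation}
The coefficient $m_{n,0}$ is constant in $x$, because the mean gradient is zero. In the absolutely convergent expansion
\[
\exp\big(n\Phi_n(\zeta,x)\big)=\sum_{j\ge0}F_{n,j}(x)\,\zeta^j,
\]
each $F_{n,j}$ is therefore a real polynomial of degree at most $j$.

We truncate this series in the manner of de la Vall\'ee Poussin. Take a real smooth function $\gamma$ with compact support in $(-\theta,\theta)$ and $\gamma(\beta)=1$. Write $\gamma(u)=\int_\R k(\tau)e^{iu\tau}d\tau$ with $k\in L^1(\R)$, and set
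\begin{equation}\label{eq:Pn}
P_n(x)=\sum_{j\ge0}\gamma(j/n)F_{n,j}(x)=\int_\R k(\tau)\exp\big(n\Phi_n(e^{i\tau/n},x)\big)\,d\tau .
\end{equation}
The first expression shows that $\deg P_n\le\theta n$. The second, together with \eqref{eq:RePhi}, shows that $|P_n|\le\|k\|_{L^1}e^{nQ}$.

It remains to compute the local limit. We have
\begin{align*}
n\Phi_n(e^{i\tau/n},a_n+y/n)-nQ(a_n)
={}&n\big(\ell_n(a_n)-Q(a_n)\big)+\sum_jm_{n,j}(a_n)\,n(e^{ij\tau/n}-1)\\
&+\sum_j\ip{\nabla m_{n,j}}{y}\,e^{ij\tau/n}.
\end{align*}
By \eqref{eq:ell} and \eqref{eq:beta}, for each $\tau$ this tends to $b+i\beta\tau+\ip{\xi}{y}$, locally uniformly in $y$. Its real part is at most $n(Q(a_n+y/n)-Q(a_n))$, which stays bounded for $y$ in a compact set. Dominated convergence in \eqref{eq:Pn} gives the limit $\gamma(\beta)e^{b+\ip{\xi}{y}}=e^{b+\ip{\xi}{y}}$.
\end{proof}

\subsection{Existence of approximants inside $D$}
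The strict inequality $\kappa<1$ leaves a fixed fraction of the degree unused, and we spend it on localization.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $w^nP_n\to f$ uniformly. Then $f$ is continuous and vanishes outside $\Omega$, and the norms $\|w^nP_n\|_\infty$ are bounded. So $f$ vanishes at every point where \eqref{eq:decay} holds with $B<0$. By Proposition~\ref{prop:outside} and continuity, it vanishes on $\Omega\setminus D$.

Conversely, let $f$ be continuous and vanish outside $D$. It is the uniform limit of the functions $\operatorname{sign}(f)\max\{|f|-\epsilon,0\}$, whose supports are compact subsets of $D$. It is therefore enough to verify the hypothesis of Proposition~\ref{prop:criterion} for $\cP_n=w^n\Pi_n$ and a compact set $A\subset D$.

By Lemma~\ref{lem:kappa}, we can fix $\theta$ with $\max_A\kappa<\theta<1$. Take $J_n$ and $\chi$ from Lemma~\ref{lem:peak} with $\delta=1-\theta$. Choose $r\in(0,1]$ and $M$ such that $Q\le M$ within distance $r$ of $A$. By \eqref{eq:growth}, there is $R\ge1$ such that
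\begin{equation}\label{eq:R}
4e^Mr^{-1}|x-a|^2\,w(x)\le\tfrac12\qquad\text{whenever }a\in A\text{ and }|x-a|\ge R .
\end{equation}

Let $a_n\to a$ in $A$. Apply Lemma~\ref{lem:blowup} to $F=Q$ to obtain a subsequence and $q$. Given $\xi\in G(q)$, take $\ell_n$ and $b$ from that lemma, and then $P_n$ from Proposition~\ref{prop:tangent}. Put
\[
p_n(x)=e^{-b}\,w(x)^nP_n(x)\,J_n\big((x-a_n)/R\big).
\]
Then $p_n\in\cP_n$. Condition (ii) holds with the kernel $y\mapsto\chi(y/R)$, which depends only on $A$ and $w$.

For $|x-a_n|\le R$, condition (i) follows from $w^n|P_n|\le C$ and Lemma~\ref{lem:peak}(b). Now let $|x-a_n|>R$. We have $|P_n|\le Ce^{nM}$ on the ball of radius $r$ about $a_n$. Chebyshev's inequality on the line through $a_n$ and $x$ gives
\[
|P_n(x)|\le Ce^{nM}(2|x-a_n|/r)^n .
\]
By Lemma~\ref{lem:peak}(c), the factor $J_n$ is at most $(2|x-a_n|)^n$ in absolute value. Hence \eqref{eq:R} yields $|p_n(x)|\le C2^{-n}$, and (i) holds here as well.
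\end{proof}

The proof also locates the contact set of the weighted extremal function
\[
V(x)=\sup\big\{\tfrac1n\log|P(x)|:\ n\ge1,\ P\in\Pi_n,\ \|w^nP\|_\infty\le1\big\}.
\]

\begin{corollary}\label{cor:contact}
The set $D$ is the interior of $\{x\in\Omega:V(x)=Q(x)\}$.
\end{corollary}

\begin{proof}
Clearly $V\le Q$. For $a\in D$, apply Proposition~\ref{prop:tangent} with $\theta=1$, $a_n=a$, and $\ell_n$ a fixed supporting function at $a$. This gives $V(a)=Q(a)$. By Proposition~\ref{prop:outside}, every point of $\Omega\setminus D$ is a limit of points where $V<Q$.
\end{proof}

\subsection{Examples: computing the approximation set}
Evaluating $\kappa$ means maximizing a concave function of $v\in\R^d$, and this can often be done by hand.

\begin{example}\label{ex:freud}
Let $Q(x)=\|x\|^\alpha$, where $\alpha\ge1$ and $\|\cdot\|$ is any norm on $\R^d$. Let $\|a\|=r>0$ and let $\Lambda$ be a norming functional of $a$. Then $\|a+sv\|\ge|r+s\Lambda(v)|$, with equality when $v$ is a multiple of $a$. So we may take $v=-ta$. The function $t\mapsto\Psi(a,-ta)$ is concave, and it is stationary at $t=1$ because $\omega$ is symmetric about $s=1$. Substituting $u=1-s$, symmetrizing and integrating by parts, we find
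\[
\kappa(a)=c_\alpha\|a\|^\alpha,\qquad c_\alpha=\frac{2\alpha}{\pi}\int_0^1\frac{u^\alpha}{\sqrt{1-u^2}}\,du .
\]
Thus $D$ is the open ball of radius $c_\alpha^{-1/\alpha}$ in the given norm. For $d=1$ this is the Mhaskar--Rakhmanov--Saff interval.
\end{example}

\begin{example}
If $Q(x)=\sum_iQ_i(x_i)$, the maximization in \eqref{eq:kappa} separates, and $\kappa(a)=\sum_i\kappa_i(a_i)$. Since $c_1=2/\pi$ and $c_2=1$, the uniform limits of $e^{-n(|x_1|+x_2^2)}P_n(x_1,x_2)$ are exactly the continuous functions that vanish outside
\[
D=\big\{(x_1,x_2):\ \tfrac2\pi|x_1|+x_2^2<1\big\}.
\]
In particular, they need not vanish along the line $x_1=0$, where $Q$ is not differentiable.
\end{example}

\section{Conclusions and extensions to other weights}\label{sec:future}

Signed combinations of powers of supporting functions follow the $n$-th power of a convex function with vanishing relative error, at smooth and singular points alike. From this we obtained the Weierstrass theorem for continuous log-concave weights in every dimension, with an explicit approximation set, as well as Kro\'o's conjecture.

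The proof of Proposition~\ref{prop:criterion} is by contradiction and gives no rate of convergence. Two classes of weights also fall outside our results. The first consists of weights on a closed convex set that do not vanish on its boundary, where the boundary points require a separate analysis. The second consists of weights for which only $1/w$ is convex. This class contains the weights of both Section~\ref{sec:forms} and Section~\ref{sec:weights}. The rescaled limits are still convex for such weights, so Proposition~\ref{prop:criterion} remains available. What is missing is an analogue of Proposition~\ref{prop:tangent}, and we do not know whether restrictions to lines still determine the approximation set.

\end{document}
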